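\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Fr}{\mathrm F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Lower Bounds for All Semidefinite Relaxations of\\
Low-Rank Tensor Regression and Autoregression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In low-rank tensor autoregression, nonconvex least squares needs a sample size
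close to the sum of the mode sizes, whereas the known tractable convex methods
need about their product. This paper shows that no semidefinite relaxation of
subexponential size closes the gap. The main theorem bounds from below the
Gaussian width of any convex set with a semidefinite description of size $s$,
using one moment of the inner product of two random points in the set. For
rank-one tensors with $k$ modes of size $q$, the squared width is at least of
order $q^{k/2}/(\log s)^{k/2-1}$. For even $k$ this is sharp up to logarithmic
factors, from polynomial to exponential size. Lower bounds follow for
regularized tensor regression and autoregression, for every regularizing norm
of the given size and every tuning parameter. No computational conjecture is
used. The proof rests on a martingale argument which shows that a truncated
posterior moment matrix is almost positive semidefinite. The same theorem shows
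that the cut polytope on $m$ vertices has semidefinite extension complexity
$2^{\Omega(m)}$.
\end{abstract}

\section{Introduction}

A time series of tensors with mode sizes $q_1,\dots,q_n$ has $Q=\prod_i q_i$
coordinates, so even a first-order autoregression has $Q^2$ coefficients.
Low-rank structure reduces this number greatly. Cai et al.\ (2025) extract a few
response and covariate features by canonical polyadic (CP) decomposition. For
fixed order and ranks, their bound on the least squares error from $T$
observations has order $(\sum_i q_i/T)^{1/2}$. In their ocean temperature
example $\sum_i q_i=99$, $T=503$ and $Q=14637$, so it matters whether the sum or
the product governs the sample size. Their estimator is the global minimizer of
a nonconvex loss, and they search for it from random starting points. This
leaves open whether a tractable method can have the same guarantee.

Convex relaxation is the standard route to such guarantees. The accuracy of a
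relaxation is analyzed through its Gaussian width, and Chandrasekaran and Jordan
(2013) proposed trading this width against computing time. The tensor nuclear
norm has the smallest width and is statistically effective (Raskutti et al.,
2019), but it is NP-hard to compute (Friedland and Lim, 2018). Sums of nuclear
norms of matricizations are tractable and provably inefficient (Mu et al., 2014;
Oymak et al., 2015). Square matricizations do better (Mu et al., 2014), and give
the rate $(Q/T)^{1/2}$ in autoregression (Wang et al., 2024). Further norms come
from the sum-of-squares hierarchy (Barak and Moitra, 2016; Rauhut and Stojanac,
2021). All these tractable norms are represented by semidefinite programs, and
one may hope that a better program has yet to be found.

The evidence against this hope is of three kinds. The first is conditional on a
planted clique or low-degree conjecture (Zhang and Xia, 2018; Brennan and
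Bresler, 2020; Luo and Zhang, 2024; Tang et al., 2026). The second concerns only
the sum-of-squares hierarchy, for which Hopkins et al.\ (2017) and Potechin and
Rajendran (2022) proved lower bounds on random tensors up to a degree that is a
small power of the dimension. The third covers all semidefinite programs but is
for worst-case objectives (Lee et al., 2015; Harrow et al., 2019). For
approximation problems, those bounds exclude only quasi-polynomial size. Stronger
results hold for linear programs (Kothari et al., 2017), including results for
random objectives (Brown-Cohen and Raghavendra, 2020).

The first contribution of this paper is a lower bound that is unconditional,
covers all semidefinite programs, holds for random objectives, and reaches
exponential size. Suppose that a convex set $K$ has a semidefinite description of
size $s$ and contains a random unit vector $v$. Let $v'$ be an independent copy
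of $v$, and let $\omega$ be the $L^{2D}$ norm of $\ip{v}{v'}$, where
$D\approx\log s$. Whenever $\omega$ is below an absolute constant, the Gaussian
width satisfies
\[
w(K)\ \gtrsim\ \sqrt{D/\omega}.
\]
This is the threshold predicted by the low-degree method (Kunisky et al., 2022).
For tensors of even order it determines the best tradeoff between size and width
up to logarithmic factors. It also gives the bound $2^{\Omega(m)}$ for the cut
polytope on $m$ vertices. The best earlier bound known to us is
$2^{\Omega(m^{2/13})}$, due to Lee et al.\ (2015).

The second contribution is to derive the statistical consequences. In regression
on Gaussian tensors with $m$ modes of size $p$, every norm of polynomial size
needs about $p^{m/2}$ observations, even for a rank-one coefficient and no noise.
In autoregression, every such norm behaves as though the model had about $Q$
parameters, in a sense made precise in Theorem~\ref{thm:ar}. This is the number
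of parameters of a reduced-rank model that ignores the tensor structure.

Section~\ref{sec:method} sets out the models, the relaxations and the main
construction. Section~\ref{sec:theory} states the results, and
Section~\ref{sec:conclusion} discusses their limits. All proofs are in the
appendices.

Tensors are identified with their vectorizations, and $\|\cdot\|$ or
$\|\cdot\|_\Fr$ denotes the Euclidean norm. The Gaussian width of
$K\subset\R^N$ is $w(K)=\E\,h_K(g)$, where $h_K(g)=\sup_{z\in K}\ip{g}{z}$ and
$g\sim N(0,\Id)$. For a symmetric matrix $H$ we write
$\ell(H)=\max\{0,-\lambda_{\min}(H)\}$. The letters $c$ and $C$ denote positive
absolute constants that may change between occurrences.

\section{Methodology}\label{sec:method}

\subsection{Tensor regression and autoregression}

The regression model is
\begin{equation}\label{eq:reg}
y_t=\ip{X_t}{A}+\sigma\varepsilon_t,\qquad 1\le t\le T,
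\end{equation}
where $A,X_t\in\R^{p_1\times\dots\times p_m}$ and $0\le\sigma\le1$. The errors
$\varepsilon_t$ and the entries of the $X_t$ are independent standard normal
variables. The autoregression model for the vectorized series is
\begin{equation}\label{eq:ar}
y_t=Ay_{t-1}+e_t,\qquad e_t\ \text{i.i.d.}\ N(0,\Id_Q),
\end{equation}
where $A\in\R^{Q\times Q}$ is viewed as a tensor with $2n$ modes. We observe
$y_0,\dots,y_T$ from the stationary solution, and write
$\|\Delta\|_T^2=T^{-1}\sum_{t=1}^T\|\Delta y_{t-1}\|^2$ for the in-sample
prediction norm. In both models $\cL_T$ is the average squared residual.

Our lower bounds use only rank-one coefficients. A \emph{sign tensor} of size
$q_1\times\dots\times q_k$ is an outer product $u_1\circ\dots\circ u_k$ in which
each $u_i$ has entries $\pm q_i^{-1/2}$. For \eqref{eq:reg}, let
$\cF_{\rm reg}$ be the set of sign tensors. For \eqref{eq:ar}, assume that $q_1$
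is even and split the first mode into two halves. Let $\cF_{\rm AR}$ be the set
of matrices $UV^\top$, where $U$ and $V$ are sign tensors of size
$(q_1/2)\times q_2\times\dots\times q_n$ placed on the first and second half,
respectively. We take $A=aA_0$ with $A_0\in\cF_{\rm AR}$ and $0<a\le1$. Then
$A^2=0$, so the series is stationary. This is the model of Cai et al.\ (2025)
with one lag and one feature on each side.

\subsection{Semidefinite relaxations}

\begin{definition}[Gouveia et al., 2013]
A set $K\subset\R^N$ has a \emph{lift of size $s$} if
$K=\{\Pi(Z):Z\in\mathcal A,\ Z\succeq0\}$ for an affine subspace $\mathcal A$ of
the symmetric $s\times s$ matrices and an affine map $\Pi$.
\end{definition}

Affine images and affine sections do not increase the size. Intersecting with a
set $\{z\in\R^N:\|Rz\|\le1\}$ adds at most $N+1$ to it, by a Schur complement.
The nuclear norm ball of $d_1\times d_2$ matrices has a lift of size $d_1+d_2$.

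A norm $\cR$ on a tensor space \emph{has size $s$} if its unit ball has a lift
of size $s$. It is \emph{normalized} if $\cR\ge\|\cdot\|_\Fr$, with equality on
rank-one tensors. For example, any average of nuclear norms of matricizations is
normalized. The norm is used in one of the programs
\[
\text{(P) }\min\ \cL_T+\tau\cR,\qquad
\text{(R) }\min\{\cR:\cL_T\le\tau\},\qquad
\text{(N) }\min\{\cL_T:\cR\le\tau\},
\]
where $\tau>0$ in (P) and $\tau\ge0$ otherwise. The tuning parameter may depend
on the data and on $A$. Every solution $\widehat A$ of any of these programs
minimizes $\cL_T$ over $\{B:\cR(B)\le\cR(\widehat A)\}$. We call a tensor with
this property a \emph{path point}.

\subsection{Constructing a spurious solution}\label{sec:construction}

To show that $K$ is wide, we construct a point of $K$ that fits pure noise.
Define Hermite polynomials by
$\exp(zy-z^2b/2)=\sum_j z^j\He_j(y;b)/j!$. For $\lambda>0$ and an integer
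$D\ge1$, put
\begin{equation}\label{eq:mu}
\mu(g,v)=\sum_{j=0}^{2D}\frac{\lambda^j}{j!}\,\He_j(\ip{g}{v};\|v\|^2).
\end{equation}
This is the likelihood ratio of $N(\lambda v,\Id)$ to $N(0,\Id)$, truncated at
degree $2D$. It is the signed weight used in the pseudo-calibration method of
Barak et al.\ (2019). Let $v$ be a random point of $K$ with lift $Z(v)$. For a
unit vector $v$, the weighted average $\E_v[\mu(g,v)v]$ has expected inner
product $\lambda$ with $g$. After normalization it lies in $K$, provided that
\[
M(g)=\E_v[\mu(g,v)Z(v)]
\]
is positive semidefinite. Proving this is the hard step in sum-of-squares lower
bounds, where it is done by a combinatorial analysis of the particular lift.

We prove approximate positivity for an arbitrary lift. As in stochastic
localization (Eldan, 2013), we reveal $g$ along a Brownian path. The new step is
to embed $M$ in the block Hankel matrix $H_t$ of all truncated moments. The Hankel
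structure makes $H_t$ a martingale whose quadratic variation is at most
$H_t^2\,dt$. Such a martingale behaves like geometric Brownian motion, in that a
negative part which starts very small stays small.

\section{Theoretical properties}\label{sec:theory}

\subsection{Gaussian width of semidefinite relaxations}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Let $K$ be a
subset of the unit ball of $\R^N$ with a lift of size $s$. Let $v,v'$ be
independent copies of a finitely supported random vector with
$\Pp(v\in K,\ \|v\|\ge1/4)\ge1/4$. Suppose that $D\ge\max(1,\log s)$ is an
integer and that
\[
\E\ip{v}{v'}^{2D}\le\omega^{2D}\qquad\text{for some }0<\omega\le c_0 .
\]
Then $w(K)\ge c_0\sqrt{D/\omega}$.
\end{theorem}

The term of degree $2D$ in the squared norm of the low-degree likelihood ratio
is $\lambda^{4D}\E\ip{v}{v'}^{2D}/(2D)!$. It becomes large when $\lambda^2$
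exceeds a multiple of $D/\omega$; see Kunisky et al.\ (2022), and Bandeira et
al.\ (2022) for the related overlap criterion. Theorem~\ref{thm:main} turns this
heuristic threshold into a bound on every semidefinite program of size at most
$e^D$.

For a tensor space with $k$ modes and $N$ entries, define
\begin{equation}\label{eq:kappa}
D=\lceil\log(3s)\rceil,\qquad \kappa_s=\frac{\sqrt N}{(2D)^{k/2-1}}.
\end{equation}

\begin{assumption}[Size]\label{as:size}
$s\ge N$ and $\kappa_s\ge C_0D$, where $C_0$ is a sufficiently large absolute
constant.
\end{assumption}

A lift can always be padded, so the first condition is harmless. When the $k\ge2$
modes all have size $q$ and $q$ is large, the second holds for $s\le e^{cq}$.

\begin{theorem}\label{thm:width}
\textup{(a)} Under Assumption~\ref{as:size}, every set $K$ that has a lift of size
$s$ and contains all rank-one tensors of unit norm satisfies
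$w(K)^2\ge c\kappa_s$.

\textup{(b)} If $k$ is even, all modes have size $q\ge2$ and $2N\le s\le e^q$,
then some such set satisfies $w(K)^2\le C_k(\log q)^{k/2}\kappa_s$, where $C_k$
depends only on $k$.
\end{theorem}

Part (b) is known, and is included to show that (a) is sharp. It goes back to
Bhattiprolu et al.\ (2017) and Raghavendra et al.\ (2017), and our proof uses the
matrices of Wein et al.\ (2019) and Hastings (2020). The unit ball of the tensor
nuclear norm has width at most $k\sqrt q$. Thus, for fixed $k\ge3$, approximating
this ball within any constant factor requires size $e^{\Omega(q)}$. Part (a) also
applies to the sum-of-squares relaxation of degree $d$, for which
$\log s\lesssim d\log q$, at all degrees up to order $q/\log q$.

\begin{remark}
The bound holds for relaxations of CP, Tucker, tensor train and tensor ring
models, because each contains the rank-one tensors. Sparse loadings, an extension
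suggested by Cai et al.\ (2025), can be treated in the same way. Let $r$ divide
$q$, and let each loading have one entry $\pm r^{-1/2}$ placed at random in each of
$r$ equal blocks. Bernstein's inequality gives
$\omega\le\{C(\sqrt{D/q}+D/r)\}^k$. For $s\ge N$ and $D\le cr$,
Theorem~\ref{thm:main} then gives a squared width of at least
$c^kD\min(\sqrt{q/D},\,r/D)^k$.
\end{remark}

Theorem~\ref{thm:main} is not specific to tensors. The correlation polytope is
$\mathrm{COR}_m=\mathrm{conv}\{zz^\top:z\in\{0,1\}^m\}$. It is affinely isomorphic
to the cut polytope on $m+1$ vertices.

\begin{corollary}\label{cor:cut}
For all sufficiently large $m$, every lift of $\mathrm{COR}_m$ has size at least
$e^{cm}$.
\end{corollary}

\subsection{Tensor regression}

In model \eqref{eq:reg} we have $k=m$ and $N=\prod_jp_j$.

\begin{theorem}\label{thm:reg}
Suppose that Assumption~\ref{as:size} holds and that $\cR$ has size $s$. There is
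an absolute constant $c_1>0$ such that the following holds for at least half of
the tensors $A\in\cF_{\rm reg}$. If $0<\eta\le1/2$ and $T\le c_1\eta^2\kappa_s$,
then with probability at least $1-2\exp(-c_1\eta^2\kappa_s/2)$ every solution of
\textup{(P)} or \textup{(R)}, for every $\tau$, satisfies
\[
\cR(\widehat A)\le\eta\,\cR(A).
\]
If $\cR$ is normalized, this holds for every rank-one $A$ of unit norm, and it
implies $\|\widehat A-A\|_\Fr\ge1-\eta$.
\end{theorem}

Taking $\sigma=\tau=0$ in (R) shows that exact recovery from noiseless data needs
$T\gtrsim p^{m/2}/(\log s)^{m/2-1}$ when all modes have size $p$ and $m$ is fixed.
The tensor has fewer than $mp$ free parameters. For even $m$, the square norm of
Mu et al.\ (2014) succeeds with $T\asymp p^{m/2}$. It is therefore optimal, up to
logarithmic factors, among all norms of polynomial size.

\subsection{Tensor autoregression}

In model \eqref{eq:ar} we have $k=2n$ and $N=Q^2$, so that
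$\kappa_s=Q/(2D)^{n-1}$. Put $\delta_T=\min\{a,\sqrt{\kappa_s/T}\}$.

\begin{theorem}\label{thm:ar}
Suppose that Assumption~\ref{as:size} holds, that $\cR$ has size $s$, and that
$T\ge C_0D$. For at least half of the matrices $A_0\in\cF_{\rm AR}$, and for all
of them if $\cR$ is normalized, the following statements hold with probability at
least $1-C/s$ when $A=aA_0$.
\begin{itemize}
\item[(a)] Every path point satisfies $\|\widehat A-A\|_T\ge c\,\delta_T$ or
$\cR(\widehat A-A)\ge\cR(A)/4$.
\item[(b)] There is a tensor $B$ with $\cR(B)<\cR(A)$, $\cL_T(B)<\cL_T(A)$ and
$\|B-A\|_\Fr\ge c\,\delta_T$.
\item[(c)] If $\cR$ is normalized, every solution of \textup{(R)} with
$\tau\ge\cL_T(A)$ satisfies $\|\widehat A-A\|_\Fr\ge c\,\delta_T$.
\end{itemize}
\end{theorem}

By (a), whatever the tuning, the estimator either has prediction error of order
at least $\delta_T$ or is inconsistent in its own norm. By (b), the relaxed model
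contains a distant tensor that fits better than the truth. Hence no error bound
that starts from the inequality $\cL_T(\widehat A)\le\cL_T(A)$, as that of Cai et
al.\ (2025) does, can beat $\delta_T$ over the relaxed set. Part (c) bounds the
Frobenius error whenever the tuning makes the truth feasible.

For fixed $n$ and polynomial size, $\kappa_s$ equals $Q$ up to logarithmic
factors. The rate $\sqrt{Q/T}$ is already attained by the nuclear norm of the
$Q\times Q$ matrix (Negahban and Wainwright, 2011), which makes no use of the
tensor structure. When $n\ge2$ and all modes have size $q$, reducing $\kappa_s$ to
the order of $\sum_iq_i$ requires $s=e^{\Omega(q)}$.

\section{Conclusion and discussion}\label{sec:conclusion}

The small parameter count of a low-rank tensor model does not survive
semidefinite relaxation. The squared width of a relaxation of size $s$ is at
least of order $\kappa_s$, and for even order and equal mode sizes this is attained
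up to logarithmic factors. The result comes from a general inequality that needs
only one moment calculation in each application.

Three limitations suggest further work. First, the theorems concern semidefinite
relaxations. They do not cover all polynomial-time algorithms, and in particular
they do not cover alternating least squares. Second, the proof uses Gaussian
noise, and we have not treated other error distributions. Third,
Theorem~\ref{thm:ar}(a) does not exclude an estimator that predicts well while
being inconsistent in the norm used to compute it.

\appendix
\section{Proof of Theorems}

We use Gaussian concentration throughout: a $1$-Lipschitz function of a standard
normal vector exceeds its mean by $u$ with probability at most $e^{-u^2/2}$, and
likewise for the lower tail.

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: normalizing the lift.} Let $\pi_0$ be the law of $v$ conditioned on
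$\{v\in K,\ \|v\|\ge1/4\}$. For each point in its support choose
$Z_0(v)\in\mathcal A$ with $Z_0(v)\succeq0$ and $\Pi(Z_0(v))=v$. Write
$\E_{\pi_0}Z_0=RR^\top$, where $R$ has full column rank. The range of each
$Z_0(v)$ lies in that of $R$, so $Z_0(v)=RZ_1(v)R^\top$ with $Z_1(v)\succeq0$ and
$\E_{\pi_0}Z_1=\Id$. Let $Z(v)$ be the block diagonal matrix with blocks $Z_1(v)$
and $1$. Since $\mathcal A$ and $\Pi$ are affine, for any real coefficients $c_v$,
\begin{equation}\label{eq:feasible}
\sum_vc_vZ(v)\succeq0\ \text{ and }\ \sum_vc_v>0
\quad\Longrightarrow\quad
\frac{\sum_vc_vv}{\sum_vc_v}\in K .
\end{equation}
We have $\E_{\pi_0}Z=\Id$ and $\E_{\pi_0}\tr Z\le2s$. Let $\pi$ be $\pi_0$
conditioned on $\{\tr Z\le4s\}$, an event of probability at least $1/2$. In total
we have conditioned on an event of probability at least $1/8$. For independent
draws $v,v'$ from $\pi$, it follows that
\begin{equation}\label{eq:moments}
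\E_\pi|\ip{v}{v'}|^j\le64\,\omega^j\quad(0\le j\le2D),
\qquad 0\le\tr\{Z(v)Z(v')\}\le16e^{2D}.
\end{equation}

\emph{Step 2: a feasible point.} Let $\gamma=e^{-16}$ and
$\lambda^2=\gamma D/\omega$. With $\mu$ as in \eqref{eq:mu}, put
\[
M(g)=\E_\pi[\mu(g,v)Z(v)],\qquad L(g)=\E_\pi\mu(g,v),\qquad
\epsilon(g)=1+\ell(M(g)).
\]
Lemma~\ref{lem:hankel}, \eqref{eq:moments} and the inequality $j+1\le2^j$ give
\[
\|\ell(M(g))\|_{L^4}
\le32e^{4D}\Big\{\sum_{j>D}(2\gamma)^j\Big\}^{1/2}
\le32e^{4D}(2\gamma)^{D/2}\le1 .
\]
Hence $\|\epsilon\|_{L^2}\le2$. By definition $M+\epsilon\,\Id\succeq\Id$. Its
last diagonal entry is $p:=L+\epsilon$, so $p\ge1$. Apply \eqref{eq:feasible} with
$c_v=\pi(v)\mu(g,v)+\epsilon(g)\pi_0(v)$, and write $\bar v=\E_{\pi_0}v$. For
every $g$ we obtain
\begin{equation}\label{eq:pointwise}
p(g)\,h_K(g)\ \ge\ \E_\pi[\mu(g,v)\ip{g}{v}]+\epsilon(g)\ip{g}{\bar v}.
\end{equation}

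\emph{Step 3: taking expectations.} The Hermite polynomials satisfy
\[
\E_g\big[\He_j(\ip{g}{v};\|v\|^2)\,\He_l(\ip{g}{v'};\|v'\|^2)\big]
=\mathbf 1\{j=l\}\,j!\,\ip{v}{v'}^j .
\]
Thus $\E_g[\mu(g,v)\ip{g}{v}]=\lambda\|v\|^2\ge\lambda/16$. Since
$\|\bar v\|\le1$, inequality \eqref{eq:pointwise} and Cauchy--Schwarz give
\begin{equation}\label{eq:lower}
\E[p\,h_K]\ge\lambda/16-2 .
\end{equation}
The same identity gives $\E L=1$ and
$\E L^2=\sum_{j\le2D}\lambda^{2j}\E_\pi\ip{v}{v'}^j/j!\le64e^{\gamma D}$.
Therefore $\E p\le3$ and $\|p\|_{L^2}\le10e^D$. The function $h_K$ is
$1$-Lipschitz and has mean $w=w(K)\ge0$. Integrating its tail bound gives
$\E(h_K-w-2\sqrt D)_+^2\le2e^{-2D}$. Since $p\ge0$,
\[
\E[p\,h_K]\le(w+2\sqrt D)\,\E p+\|p\|_{L^2}\|(h_K-w-2\sqrt D)_+\|_{L^2}
\le3w+6\sqrt D+15 .
\]
Together with \eqref{eq:lower}, this gives $w\ge\lambda/48-8\sqrt D$. If
$\omega\le\gamma/768^2$, then $\lambda\ge768\sqrt D$ and so $w\ge\lambda/96$. The
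theorem follows with $c_0=\gamma/768^2$. \qed

\subsection{Proof of Theorem \ref{thm:width}}

(a) The intersection of $K$ with the unit ball has a lift of size at most $3s$.
Let $v$ be a uniformly random sign tensor. By Lemma~\ref{lem:overlap}(a) we may
take $\omega=(2D)^{k/2}/\sqrt N=2D/\kappa_s$, which is at most $c_0$ by
Assumption~\ref{as:size}. Theorem~\ref{thm:main} gives the claim. The same
argument applies to any subset of the unit ball that has a lift of size $3s$ and
contains half of the sign tensors.

(b) Write $k=2n$ and $r=\lfloor\log(s/2)/(k\log q)\rfloor$, so that
$1\le r\le q$. Let $\mathcal S_r$ have an orthonormal basis $e_\beta$ indexed by
the vectors $\beta\in\mathbb Z_{\ge0}^q$ with sum $r$. For $i\le q$ define
$b_i:\mathcal S_{r-1}\to\mathcal S_r$ by
$b_ie_\beta=(\beta_i+1)^{1/2}e_{\beta+1_i}$, where $1_i$ is the $i$th coordinate
vector. Then
\[
\sum_ib_ib_i^\top=r\,\Id,\qquad \sum_ib_i^\top b_i=(q+r-1)\Id .
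\]
For a unit vector $u\in\R^q$, the vector
$u^{(r)}=\sum_\beta\binom r\beta^{1/2}u^\beta e_\beta$ has unit norm, and
$b_i^\top u^{(r)}=\sqrt r\,u_i\,u^{(r-1)}$. For
$\alpha\in\{1,\dots,q\}^k$ put
\[
C_\alpha=r^{-n}\,b_{\alpha_1}\otimes\dots\otimes b_{\alpha_n}\otimes
b_{\alpha_{n+1}}^\top\otimes\dots\otimes b_{\alpha_k}^\top ,
\]
and let $K$ be the image of the matrix nuclear norm ball under
$W\mapsto(\ip{C_\alpha}{W})_\alpha$. Each $C_\alpha$ has at most
$q^{kr}\le s/2$ rows and columns, so $K$ has a lift of size $s$. It contains
$u_1\circ\dots\circ u_k$ for any unit vectors $u_i$: take $W=\xi\zeta^\top$, where
$\xi=\bigotimes_{i\le n}u_i^{(r)}\otimes\bigotimes_{i>n}u_i^{(r-1)}$ and $\zeta$
is defined with $r$ and $r-1$ interchanged. Both $\sum C_\alpha C_\alpha^\top$ and
$\sum C_\alpha^\top C_\alpha$ equal $\{(q+r-1)/r\}^n\Id$. The bound for matrix
Gaussian series (Tropp, 2015, Theorem 4.1.1) gives
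\[
w(K)=\E\Big\|\sum_\alpha g_\alpha C_\alpha\Big\|_{\rm op}
\le\big\{2(2q/r)^n\log s\big\}^{1/2}.
\]
The claim follows from $r\ge\log(s/2)/(2k\log q)$. \qed

\subsection{Proof of Corollary \ref{cor:cut}}

Let $\theta>0$ be a small absolute constant and let $q$ be large. Put
$D=\lfloor\theta q\rfloor$ and $N=\lceil q/\theta^2\rceil$. Draw $N$ triples
independently and uniformly from $\{1,\dots,q\}^3$. For $x\in\{\pm1\}^q$, let
$v(x)\in\R^N$ have entry $x_ix_jx_l/\sqrt N$ at the triple $(i,j,l)$.

Let $x,x'$ be independent and uniform. Given $x$ and $x'$, the inner product
$\ip{v(x)}{v(x')}$ is an average of $N$ independent signs with mean
$(\ip{x}{x'}/q)^3$. By Lemma~\ref{lem:overlap}, its $L^{2D}$ norm over $x$, $x'$
and the triples is at most
\[
(6D/q)^{3/2}+C\sqrt{D/N}\le C\theta^{3/2}.
\]
Fix triples for which this bound holds over $x$ and $x'$ alone, and let
$K=\mathrm{conv}\{v(x)\}$. This is the convex hull of at most $2^q$ unit vectors,
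so $w(K)\le\sqrt{2q\log2}$. If $K$ had a lift of size at most $e^D$, then
Theorem~\ref{thm:main} would give $w(K)\ge c\,\theta^{-1/4}\sqrt q$. For small
$\theta$ this is a contradiction.

It remains to relate $K$ to the correlation polytope. Use bits $z_i=(1-x_i)/2$ and
two further bits $b,b'$ for each triple. The sum over triples of
$(z_i+z_j+z_l-b-2b')^2$ defines a nonnegative linear function on
$\mathrm{COR}_{q+2N}$. At the vertices where it vanishes, $x_ix_jx_l=1-2b$ for
every triple, and each $x$ occurs at one such vertex. Hence $K$ is an affine image
of a face of $\mathrm{COR}_{q+2N}$, and therefore of a face of $\mathrm{COR}_m$
for every $m\ge q+2N$. Taking $q$ proportional to $m$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:reg}}

Take any $A$ of unit norm such that $\cR(A)$ is at least a median of $\cR$ over
$\cF_{\rm reg}$. At least half of $\cF_{\rm reg}$ qualifies. If $\cR$ is
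normalized, every rank-one tensor of unit norm qualifies. The compact convex set
\[
K=\{B:\cR(B)\le\cR(A),\ \|B\|_\Fr\le1\}
\]
has a lift of size $3s$ and contains half of the sign tensors. By the proof of
Theorem~\ref{thm:width}(a), $w(K)^2\ge c\kappa_s$. Put $T_*=c_1\eta^2\kappa_s$,
with $c_1$ so small that $w(K)\ge5\sqrt{T_*}/\eta$.

Let $X$ be the $T\times N$ design matrix, and let
$\rho=\min_{\|u\|=1}\max_{z\in K}u^\top Xz$. Compare the process $u^\top Xz$ with
$\ip{g}{z}+\ip{g'}{u}$, where $g$ and $g'$ are independent standard normal
vectors. For unit vectors $u,u'$ and $z,z'\in K$,
\[
\|uz^\top-u'z'^\top\|_\Fr^2=\|z-z'\|^2+\ip{z}{z'}\|u-u'\|^2
\le\|z-z'\|^2+\|u-u'\|^2,
\]
with equality when $u=u'$. Gordon's inequality (Vershynin, 2018, Section 7.2)
therefore gives $\E\rho\ge w(K)-\sqrt T$. Moreover $\rho$ is $1$-Lipschitz in $X$,
and $y\sim N(0,(1+\sigma^2)\Id_T)$. With probability at least $1-2e^{-T_*/2}$,
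\[
\rho\ge w(K)-2\sqrt{T_*}\ge3\sqrt{T_*}/\eta
\qquad\text{and}\qquad \|y\|\le3\sqrt{T_*}.
\]
By the separation theorem, $XK$ contains the centered ball of radius $\rho$. So
some $B\in\eta K$ has $\cL_T(B)=0$. Comparing with $B$ shows that every solution of
(P) or (R) has $\cR(\widehat A)\le\cR(B)\le\eta\cR(A)$. If $\cR$ is normalized,
then $\|\widehat A\|_\Fr\le\eta$, which gives the last claim. \qed

\subsection{Proof of Theorem \ref{thm:ar}}

Take $A_0\in\cF_{\rm AR}$ such that $\cR(A_0)$ is at least a median of $\cR$ over
$\cF_{\rm AR}$, and rescale $\cR$ so that $\cR(A_0)=1$. If $\cR$ is normalized,
every $A_0$ qualifies and no rescaling is needed. With
$\widehat C=T^{-1}\sum_te_ty_{t-1}^\top$, we have
\begin{equation}\label{eq:expand}
\cL_T(A+\Delta)=\cL_T(A)-2\ip{\widehat C}{\Delta}+\|\Delta\|_T^2 .
\end{equation}

\emph{Step 1: the relaxed set fits the noise.} Let $E$ be the $T\times(Q/2)$ matrix
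whose rows are the first halves of $e_1,\dots,e_T$. Let $X$ have as rows the second
halves of $y_0,\dots,y_{T-1}$. These equal the second halves of
$e_0,\dots,e_{T-1}$, so $X$ and $E$ are independent standard Gaussian matrices.
Call $B$ a \emph{block matrix} if its nonzero entries lie in the rows of the first
half and the columns of the second half, and identify it with that block. For such
$B$,
\[
\|B\|_T=\|XB^\top\|_\Fr/\sqrt T,\qquad
\ip{\widehat C}{B}=\ip{E}{XB^\top}/T .
\]
Let $K_0$ be the set of block matrices with $\cR(B)\le1$, $\|B\|_\Fr\le1$ and
$\|B\|_T\le2$. Put $K=\{XB^\top/(2\sqrt T):B\in K_0\}$. Given $X$, the set $K$
lies in the unit ball and has a lift of size $3s$.

For $UV^\top$ uniform on $\cF_{\rm AR}$, let $v=XVU^\top/(2\sqrt T)$. For each
fixed $V$, the ratio $\|XV\|/\sqrt T$ lies in $[1/2,2]$ with probability at least
$1-2e^{-cT}$. By Markov's inequality, outside an event of probability $8e^{-cT}$
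this holds for at least three quarters of the $V$. At least half of $\cF_{\rm AR}$
has $\cR\le1$, so in that case $\Pp(v\in K,\ \|v\|\ge1/4\mid X)\ge1/4$.

Next, $4\ip{v}{v'}=\ip{U}{U'}\ip{XV}{XV'}/T$. By Lemma~\ref{lem:overlap}(a), both
$\ip{U}{U'}$ and $\ip{V}{V'}$ have $L^{2D}$ norm at most
\[
b:=\{2(2D)^n/Q\}^{1/2}=2(D/\kappa_s)^{1/2}.
\]
Given $V$ and $V'$, the quantity $\ip{XV}{XV'}/T$ is an average of $T$ independent
products of two standard normal variables, with mean $\ip{V}{V'}$. By
Lemma~\ref{lem:overlap}(b), the unconditional $L^{2D}$ norm of $\ip{v}{v'}$ is at
most $Cb(b+\sqrt{D/T})$. Markov's inequality shows that, with probability at least
$1-e^{-2D}$ over $X$, the moment condition of Theorem~\ref{thm:main} holds with
\[
\omega=Cb\big(b+\sqrt{D/T}\big)\le CD/\min(\kappa_s,T).
\]
This is at most $c_0$ when $C_0$ is large. Hence
$w(K)^2\ge c\min(\kappa_s,T)\ge cC_0D$.

Put $\nu_0=\max_{B\in K_0}\ip{\widehat C}{B}=2h_K(E)/\sqrt T$. We also have
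$\|A_0\|_T\le2$ except with probability $2e^{-cT}$. Given $X$, Gaussian
concentration yields $h_K(E)\ge w(K)/2$ and
$|\ip{E}{XA_0^\top}|/(2\sqrt T)\le w(K)/16$, except with probability
$3\exp\{-cw(K)^2\}$. For large $C_0$, all the failure probabilities sum to at most
$Ce^{-D}\le C/s$. On the remaining event,
\begin{equation}\label{eq:event}
\nu_0\ge c\min\{1,\sqrt{\kappa_s/T}\}\ge c\,\delta_T,\qquad
|\ip{\widehat C}{A_0}|\le\nu_0/8,\qquad \|A_0\|_T\le2 .
\end{equation}

\emph{Step 2: part (a).} Let $B_1$ maximize $\ip{\widehat C}{B}$ over
$K_1=\{B:\cR(B)\le1,\ \|B\|_T\le2\}$, and let $\nu\ge\nu_0$ be the maximum. Let
$\widehat A=A+\Delta$ be a path point. We may suppose that $\cR(\Delta)\le a/4$ and
$\|\Delta\|_T\le a/2$, since otherwise (a) holds. Then $4\Delta/a\in K_1$, and
$\rho:=\cR(\widehat A)$ lies in $[3a/4,5a/4]$. The derivative of $\cL_T$ at
$\widehat A$ in the direction $\rho B_1-\widehat A$ is nonnegative. By
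\eqref{eq:expand} and \eqref{eq:event}, this implies
\[
\tfrac34a\nu\le\rho\nu
\le\ip{\widehat C}{A}+\ip{\widehat C}{\Delta}+\|\Delta\|_T\|\rho B_1-A\|_T
\le\tfrac18a\nu+\tfrac14a\nu+5a\|\Delta\|_T .
\]
Hence $\|\Delta\|_T\ge\nu/14\ge c\,\delta_T$.

\emph{Step 3: parts (b) and (c).} Let $B_0\in K_0$ attain $\nu_0$. Put
$\beta=\min\{1,\nu_0/(18a)\}$ and $B=A+\beta a(B_0/2-A_0)$. By convexity
$\cR(B)\le a-\beta a/2$. By \eqref{eq:expand} and \eqref{eq:event},
\[
\cL_T(B)-\cL_T(A)\le-\tfrac34\beta a\nu_0+9\beta^2a^2<0 .
\]
Since $\|B_0\|_\Fr\le1=\|A_0\|_\Fr$, we have
$\|B-A\|_\Fr\ge\beta a/2\ge c\,\delta_T$. This proves (b). In (c), the tensor $B$
is feasible for (R). Therefore
$\|\widehat A\|_\Fr\le\cR(\widehat A)\le\cR(B)\le a-\beta a/2$, whereas
$\|A\|_\Fr=a$. The triangle inequality finishes the proof. \qed

\section{Auxiliary Lemmas}

Let $W_t=(W_{t,1},\dots,W_{t,N})$ be a standard Brownian motion in $\R^N$.

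\begin{lemma}[Persistence of positivity]\label{lem:martingale}
Let $H_t$ and $\Delta_{t,\alpha}$ be symmetric matrices whose entries are
polynomials in $(t,W_t)$. Suppose that
\[
dH_t=\sum_\alpha\Delta_{t,\alpha}\,dW_{t,\alpha}
\qquad\text{and}\qquad \sum_\alpha\Delta_{t,\alpha}^2\preceq H_t^2 .
\]
Then $\|\ell(H_t)\|_{L^4}\le e^{3t}\|H_0-H'\|_\Fr$ for every $H'\succeq0$.
\end{lemma}

\begin{proof}
Let $\varphi(x)=\min(x,0)^4$ and $f(H)=\tr\varphi(H)$. In an orthonormal
eigenbasis of $H$ with eigenvalues $x_1\le x_2\le\cdots$, the second derivative of
$f$ is
\[
\nabla^2f(H)[\Delta,\Delta]
=\sum_{i,j}\frac{\varphi'(x_i)-\varphi'(x_j)}{x_i-x_j}\,\Delta_{ij}^2 ,
\]
where the quotient is read as $\varphi''(x_i)$ if $x_i=x_j$. This standard formula
holds for polynomials by expansion. It extends to every $C^2$ function, and shows
that $f$ is $C^2$, by approximating $\varphi''$ uniformly on compact sets.

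The function $\varphi''(x)=12\min(x,0)^2$ is nonnegative and nonincreasing. For
$i\le j$ the quotient therefore lies in $[0,\varphi''(x_i)]$. By symmetry,
\[
\frac12\sum_\alpha\nabla^2f(H)[\Delta_\alpha,\Delta_\alpha]
\le\sum_i\varphi''(x_i)\Big(\sum_\alpha\Delta_\alpha^2\Big)_{ii}
\le\sum_i\varphi''(x_i)\,x_i^2=12f(H).
\]
The stochastic integral in It\^o's formula for $f(H_t)$ has mean zero, because its
integrand grows at most polynomially in $W_t$. Gr\"onwall's inequality now gives
$\E f(H_t)\le e^{12t}f(H_0)$. Finally, $\ell(H)^4\le f(H)$. Also $f(H_0)^{1/4}$ is
at most the Frobenius norm of the negative part of $H_0$, which is the distance
from $H_0$ to the positive semidefinite cone.
\end{proof}

\begin{lemma}[Truncated moment matrices]\label{lem:hankel}
Let $(v,Z)$ take finitely many values, with $v\in\R^N$ and $Z\succeq0$, and let
$(v',Z')$ be an independent copy. Let $M(g)=\E_{v,Z}[\mu(g,v)Z]$, with $\mu$ as in
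\eqref{eq:mu}. For $g\sim N(0,\Id)$,
\[
\|\ell(M(g))\|_{L^4}\le e^{3D}\bigg\{\sum_{j=D+1}^{2D}(j+1)
\Big(\frac{\lambda^2}{D}\Big)^j\,
\E\big[\tr(ZZ')\ip{v}{v'}^j\big]\bigg\}^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $u=\lambda v/\sqrt D$ and $g=W_D/\sqrt D$, and let
$\phi_j(t)=\He_j(\ip{W_t}{u};t\|u\|^2)/j!$. Then $\phi_0=1$. For $j\ge1$ we have
$\phi_j(0)=0$ and $d\phi_j=\phi_{j-1}\ip{u}{dW_t}$, as one sees by expanding the
exponential martingale $\exp(z\ip{W_t}{u}-z^2t\|u\|^2/2)$ in powers of $z$.
Moreover, $\sum_{j\le2D}\phi_j(D)=\mu(g,v)$.

For a word $I=\alpha_1\cdots\alpha_r$ in the letters $1,\dots,N$, write $|I|=r$ and
$u_I=u_{\alpha_1}\cdots u_{\alpha_r}$. Define the symmetric matrices
\[
m_I(t)=\E_{v,Z}\bigg[u_I\,Z\sum_{j=0}^{2D-|I|}\phi_j(t)\bigg],
\]
with $m_I=0$ when $|I|>2D$. They do not depend on the order of the letters in $I$,
and they satisfy
\[
dm_I=\sum_\alpha m_{I\alpha}\,dW_{t,\alpha},\qquad m_\emptyset(D)=M(g).
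\]

Let $H_t$ be the symmetric block matrix with blocks $m_{IJ}(t)$, indexed by the
words $I,J$ of length at most $2D$. Let $S_\alpha$ be the shift that maps block $J$
identically onto block $J\alpha$ if $|J|<2D$, and to zero if $|J|=2D$. The $(I,J)$
block of $H_tS_\alpha$ is $m_{IJ\alpha}(t)$. This is also true when $|J|=2D$,
because both are then zero. Hence $\Delta_{t,\alpha}:=H_tS_\alpha$ is symmetric and
$dH_t=\sum_\alpha\Delta_{t,\alpha}\,dW_{t,\alpha}$. Each nonempty word has exactly
one last letter, so $\sum_\alpha S_\alpha S_\alpha^\top$ is the orthogonal
projection onto the blocks of nonempty words. It follows that
\[
\sum_\alpha\Delta_{t,\alpha}^2
=H_t\Big(\sum_\alpha S_\alpha S_\alpha^\top\Big)H_t\preceq H_t^2 ,
\]
and Lemma~\ref{lem:martingale} applies.

Let $H'$ agree with $H_0$ on the blocks with $|I|,|J|\le D$ and vanish elsewhere.
These blocks equal $\E[u_Iu_JZ]$, so $H'\succeq0$. Every nonzero block of $H_0-H'$
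has $D<|I|+|J|\le2D$. A word of length $j$ splits as $IJ$ in $j+1$ ways, and
\[
\sum_{|I|=j}\|\E[u_IZ]\|_\Fr^2
=\Big(\frac{\lambda^2}{D}\Big)^j\,\E\big[\tr(ZZ')\ip{v}{v'}^j\big].
\]
Thus $\|H_0-H'\|_\Fr^2$ is at most the sum in the statement. Since $M(g)$ is a
principal submatrix of $H_D$, we have $\ell(M(g))\le\ell(H_D)$.
Lemma~\ref{lem:martingale} with $t=D$ finishes the proof.
\end{proof}

\begin{lemma}[Moments of inner products]\label{lem:overlap}
Let $D\ge1$ be an integer.
\begin{itemize}
\item[(a)] For independent uniform sign tensors $v,v'$ with $k$ modes and $N$
entries, $\|\ip{v}{v'}\|_{L^{2D}}\le(2D)^{k/2}/\sqrt N$.
\item[(b)] Consider an average of $T\ge D$ independent variables, each of which is
a sign or a product of two jointly Gaussian standard normal variables. It differs
from its mean by at most $C\sqrt{D/T}$ in $L^{2D}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The inner product is a product of $k$ independent factors. The $i$th factor is
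an average of $q_i$ independent uniform signs, and its moment of order $2D$ is at
most $(2D-1)!!/q_i^D\le(2D/q_i)^D$.

(b) The summands have sub-exponential norm at most $C$. Integrating Bernstein's
inequality (Vershynin, 2018, Section 2.8) gives the bound $C(\sqrt{D/T}+D/T)$.
\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Bandeira, A. S., El Alaoui, A., Hopkins, S. B., Schramm, T., Wein, A. S. and Zadik, I. (2022). The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{NeurIPS}.

Barak, B., Hopkins, S. B., Kelner, J., Kothari, P. K., Moitra, A. and Potechin, A. (2019). A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM Journal on Computing}, 48.

Barak, B. and Moitra, A. (2016). Noisy tensor completion via the sum-of-squares hierarchy. \emph{COLT}.

Bhattiprolu, V., Guruswami, V. and Lee, E. (2017). Sum-of-squares certificates for maxima of random tensors on the sphere. \emph{APPROX/RANDOM}.

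Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}.

Brown-Cohen, J. and Raghavendra, P. (2020). Extended formulation lower bounds for refuting random CSPs. \emph{SODA}.

Cai, Y., Li, L., Wang, Y. and Li, G. (2025). An efficient and interpretable autoregressive model for high-dimensional tensor-valued time series. arXiv:2506.01658.

Chandrasekaran, V. and Jordan, M. I. (2013). Computational and statistical tradeoffs via convex relaxation. \emph{Proceedings of the National Academy of Sciences}, 110.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geometric and Functional Analysis}, 23.

Friedland, S. and Lim, L.-H. (2018). Nuclear norm of higher-order tensors. \emph{Mathematics of Computation}, 87.

Gouveia, J., Parrilo, P. A. and Thomas, R. R. (2013). Lifts of convex sets and cone factorizations. \emph{Mathematics of Operations Research}, 38.

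Harrow, A. W., Natarajan, A. and Wu, X. (2019). Limitations of semidefinite programs for separable states and entangled games. \emph{Communications in Mathematical Physics}, 366.

Hastings, M. B. (2020). Classical and quantum algorithms for tensor principal component analysis. \emph{Quantum}, 4.

Hopkins, S. B., Kothari, P. K., Potechin, A., Raghavendra, P., Schramm, T. and Steurer, D. (2017). The power of sum-of-squares for detecting hidden structures. \emph{FOCS}.

Kothari, P. K., Meka, R. and Raghavendra, P. (2017). Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2022). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. In \emph{Mathematical Analysis, its Applications and Computation}. Springer.

Lee, J. R., Raghavendra, P. and Steurer, D. (2015). Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}.

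Luo, Y. and Zhang, A. R. (2024). Tensor-on-tensor regression: Riemannian optimization, over-parameterization, statistical-computational gap and their interplay. \emph{The Annals of Statistics}, 52.

Mu, C., Huang, B., Wright, J. and Goldfarb, D. (2014). Square deal: lower bounds and improved relaxations for tensor recovery. \emph{ICML}.

Negahban, S. and Wainwright, M. J. (2011). Estimation of (near) low-rank matrices with noise and high-dimensional scaling. \emph{The Annals of Statistics}, 39.

Oymak, S., Jalali, A., Fazel, M., Eldar, Y. C. and Hassibi, B. (2015). Simultaneously structured models with application to sparse and low-rank matrices. \emph{IEEE Transactions on Information Theory}, 61.

Potechin, A. and Rajendran, G. (2022). Sub-exponential time sum-of-squares lower bounds for principal components analysis. \emph{NeurIPS}.

Raghavendra, P., Rao, S. and Schramm, T. (2017). Strongly refuting random CSPs below the spectral threshold. \emph{STOC}.

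Raskutti, G., Yuan, M. and Chen, H. (2019). Convex regularization for high-dimensional multiresponse tensor regression. \emph{The Annals of Statistics}, 47.

Rauhut, H. and Stojanac, \v Z. (2021). Tensor theta norms and low rank recovery. \emph{Numerical Algorithms}, 88.

Tang, R., Han, Y. and Zhang, A. R. (2026). From reverse detection--estimation gaps to computational lower bounds for norm approximation. arXiv:2604.00966.

Tropp, J. A. (2015). An introduction to matrix concentration inequalities. \emph{Foundations and Trends in Machine Learning}, 8.

Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

Wang, D., Zheng, Y. and Li, G. (2024). High-dimensional low-rank tensor autoregressive time series modeling. \emph{Journal of Econometrics}, 238.

Wein, A. S., El Alaoui, A. and Moore, C. (2019). The Kikuchi hierarchy and tensor PCA. \emph{FOCS}.

Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. \emph{IEEE Transactions on Information Theory}, 64.

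\endgroup
\end{document}
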